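\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\db}{\bar\partial}
\newcommand{\vp}{\varepsilon}
\newcommand{\Ko}{K^\circ}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\tr}{\operatorname{tr}_H}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\sect}[1]{\bigskip\centerline{#1}\nopagebreak\medskip}
\newtheorem{thm}{Theorem}
\newtheorem{pro}{Proposition}
\newtheorem{lem}{Lemma}
\theoremstyle{remark}
\newtheorem{rem}{Remark}
\newtheorem{exa}{Example}
\renewcommand{\refname}{\centerline{\normalsize\rm REFERENCES}}

\begin{document}

\begin{center}
{\bf HOLONOMY OF LEVI FOLIATIONS AND GLOBAL REGULARITY\\ IN THE $\pmb{\db}$-NEUMANN PROBLEM}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}
\bigskip

\noindent Abstract: \ Straube and Sucheston (\cite{SS}) proved Sobolev estimates for the $\db$-Neumann operator on domains in $\C^2$ whose infinite type points form a Levi flat patch with generic edge, under several hypotheses on the leaves. We show that in every dimension a single one of these hypotheses, trivial infinitesimal holonomy, is necessary and sufficient. Necessity holds on all smooth bounded pseudoconvex domains: a complex hypersurface in the boundary with nontrivial D'Angelo class always obstructs the estimates.

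\sect{1. INTRODUCTION}

In \cite{SS}, Straube and Sucheston considered pseudoconvex domains in $\C^2$ whose points of infinite type fill a smoothly bounded Levi flat patch, with only generic complex tangencies on its edge. They obtained Sobolev estimates of all orders for the $\db$-Neumann operator under three assumptions. The leaves of the Levi foliation have trivial infinitesimal holonomy; they are closed; and the two leaves at a hyperbolic tangency are distinct and reach no other such tangency. The proof produces a closed one form defining the foliation, and with it the vector fields of Boas and Straube (\cite{BS91}, \cite{BS93}). Levi foliations defined by closed forms were studied further in \cite{FL}. Broader sufficient conditions, in terms of families of defining functions, were found in \cite{St08}, \cite{H}, \cite{HL}, and Liu and Straube (\cite{LS}) showed that in $\C^2$, Diederich--Forn\ae ss index one suffices. These conditions do not by themselves say which foliations are admissible.

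In the other direction, Barrett (\cite{B92}) showed that the estimates fail on worm domains; see \cite{B98}, \cite{BSa} for related domains, and \cite{Ch} for the failure of $C^\infty$ regularity on the worms. Dall'Ara and Mongodi (\cite{DM}) proved that a complex manifold in the boundary with nontrivial D'Angelo class forces the Diederich--Forn\ae ss index below one. To our knowledge, such a class has not been shown to obstruct Sobolev estimates on general domains, even in $\C^2$.

Here we characterize regularity in the setting of \cite{SS}, in all dimensions. Section~2 contains a version of the vector field method without uniform bounds. In section~3 we state that the estimates hold if and only if all leaves have trivial infinitesimal holonomy (Theorem~\ref{t1}), and we prove sufficiency. Necessity is proved in section~4, with no assumption on the set of infinite type points (Theorem~\ref{t2}). For complex hypersurfaces this is the converse of the main theorem of \cite{BS93}. Section~5 gives two examples. In the first, Theorem~\ref{t1} applies although the vector fields of \cite{SS} do not exist. The second shows that the assumption on the tangencies cannot be dropped.

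\sect{2. VECTOR FIELDS AND SOBOLEV ESTIMATES}

Throughout, $\Omega\subset\C^n$, $n\ge2$, is a bounded pseudoconvex domain with $C^\infty$ boundary, $\rho$ is a defining function with $|\nabla\rho|=1$ on $b\Omega$, and $K$ is the compact set of points of infinite type. We call the $\db$-Neumann operator $N_q$ {\em exactly regular} if it is continuous on $W^s_{0,q}(\Omega)$ for all $s\ge0$. Global regularity, as the term is used in \cite{SS}, means that this holds for $1\le q\le n$.

Let $H\subset Tb\Omega$ be the complex tangent bundle. Vector fields and absolutely continuous curves tangent to $H$ are called {\em horizontal}. Let $\eta=i(\partial\rho-\db\rho)$, so that $H=\ker\eta$, and let $T$ be the field on $b\Omega$ orthogonal to $H$ with $\eta(T)=1$. D'Angelo's form is $\alpha=-\mathcal L_T\eta$. Thus
\begin{equation}\label{alpha}
\alpha(X)=\eta([T,X])\qquad\text{for horizontal }X.
\end{equation}
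Replacing $(\eta,T)$ by $(e^{-h}\eta,e^hT)$ changes $\alpha|_H$ to $(\alpha-dh)|_H$. On a complex manifold in $b\Omega$, $\alpha$ is closed (\cite{BS93}), and its cohomology class is the D'Angelo class. On a Levi flat open set we have $d\eta=\alpha\wedge\eta$, and the holonomy along a loop in a leaf has derivative $\exp\oint\alpha$ (\cite{CC}). So a leaf has trivial infinitesimal holonomy precisely when $\alpha$ is exact on it.

Let $\mathcal D$ be the space of $(0,q)$-forms in the domain of $\db^*$ that are smooth on $\overline\Omega$. Put $Q(u)=\|\db u\|^2+\|\db^*u\|^2$, and let $u_N$ be the normal part of $u$. Call a complex vector field $Y$ on $\overline\Omega$ {\em benign} if $\partial\rho(Y)=0$ on $b\Omega$. We use three standard facts about $u\in\mathcal D$ (see \cite{St10}). First, for benign $Y$,
\begin{equation}\label{benign}
\|u\|^2\le CQ(u),\qquad \|Yu\|^2\le C\big(Q(u)+\|u\|\,\|u\|_1\big).
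\end{equation}
Second, if $\psi\in C^2(\overline\Omega)$ and $\psi\le0$, then
\begin{equation}\label{twist}
{\sum_I}'\sum_{j,k}\int_\Omega e^\psi\,\psi_{j\bar k}\,u_{jI}\overline{u_{kI}}\le Q(u).
\end{equation}
Third, if $b$ is continuous on $\overline\Omega$ and vanishes on $K$, then for every $\vp>0$,
\begin{equation}\label{negl}
\|bu\|^2+\|u_N\|^2\le\vp Q(u)+C_\vp\|u\|_{-1}^2 .
\end{equation}
This follows from the subelliptic estimates off $K$ (\cite{Ca}) and from $\|u_N\|_1^2\le CQ(u)$.

The next proposition is a variant of results in \cite{St08}, \cite{HL}, \cite{LS}. We prove the form we need, in which no bound is imposed on $h$.

\begin{pro}\label{p1}
Suppose that for each $\vp>0$ there are a real $h\in C^\infty(b\Omega)$ and a continuous function $m$ on $\overline\Omega$ such that $\big|(\alpha-dh)|_H\big|\le m$ on $K$ and
$$\|mu\|^2\le\vp Q(u)+C_\vp\|u\|^2_{-1},\qquad u\in\mathcal D.$$
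Then $N_q$ is exactly regular.
\end{pro}

\begin{proof}
Fix an integer $k_0$. We take $\vp$ small, depending only on $k_0$ and $n$; constants $C$ may depend on $h$. In this proof $T$ stands for a real extension of $e^hT$ to $\overline\Omega$. Adding $\rho$ times a suitable real field, we arrange that $[\bar L_n,T]$ is benign, where $L_n$ is the complex normal. The fields tangent to $b\Omega$ are generated over $C^\infty(\overline\Omega)$ by $T$ and finitely many real benign fields.

Let $\Pi$ be a smooth Hermitian matrix function that, near $b\Omega$, is the projection onto tangential forms. We let each generator $X$ act on forms as $X+\frac12\dv X+[\Pi,X(\Pi)]$. This operator is skew-symmetric and commutes with $\Pi$ near $b\Omega$, so it preserves $\mathcal D$. A {\em word} $D$ is a product of $|D|$ such operators.

Let $P=(\db,\vartheta,\sqrt\delta\,\nabla)$, where $\vartheta$ is the formal adjoint of $\db$ and $0<\delta<1$. For smooth $f$, elliptic regularization (\cite{KN}) gives $u\in\mathcal D$ with $\langle Pu,Pv\rangle=\langle f,v\rangle$ for all $v\in\mathcal D$, and $u\to N_qf$ weakly as $\delta\to0$. Set
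$$E_k=\sum_{|D|\le k}\|PDu\|,\qquad W_k=\sum_{|D|<k}\|Du\|_1 .$$
We show by induction that $E_k\le C\|f\|_k$ for $k\le k_0$, uniformly in $\delta$. The case $k=0$ is clear.

Every vector field is a multiple of $T$ plus a benign field. Reordering words and using (\ref{benign}) therefore gives $W_k\le C(\|T^ku\|+E_{k-1}+\sqrt{E_{k-1}W_k})$, so
\begin{equation}\label{W}
W_k\le C(\|T^ku\|+E_{k-1}).
\end{equation}
In particular $W_{k-1}\le CE_{k-1}$, and $\|D'Pu\|\le CE_{k-1}$ for $|D'|<k$. For $|D|=k$,
$$\|PDu\|^2=\langle Df,Du\rangle+\langle[P,D]u,PDu\rangle+\langle Pu,[D^*,P]Du\rangle .$$
Now $[D^*,P]D$ equals $-D^*[P,D]$ plus terms $D'P'D''$ with $P'$ of first order and $|D'|,|D''|<k$. Since $DPu=PDu-[P,D]u$, taking real parts yields
\begin{equation}\label{agmon}
\|PDu\|^2=\operatorname{Re}\langle Df,Du\rangle+\|[P,D]u\|^2+O(E_{k-1}W_k).
\end{equation}
As $\|[P,D]u\|\le CW_k$, (\ref{W}) and (\ref{agmon}) reduce the induction step to a bound for $v=T^ku$.

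The $\db$ and $\vartheta$ components of $[P,T]$ have the form $aT$ plus benign derivatives and terms of order zero. In a special boundary frame, the principal parts of $\db$ and $\vartheta$ are $\sum\bar\omega_j\wedge\bar L_j$ and $-\sum\iota_jL_j$, with $\iota_j$ the adjoint of $\bar\omega_j\wedge$. By (\ref{alpha}), the terms with $j<n$ contribute $(\alpha-dh)(\bar L_j)$ and its conjugate to $a$. The term $\bar L_n$ contributes nothing. The contribution of $\iota_nL_n$ vanishes on tangential forms, because the zero order part of $T$ preserves them at $b\Omega$. Hence
$$|av|\le C_nm|v|+C|v_N|+b|v|,$$
with $b$ continuous and zero on $K$. The $\sqrt\delta\,\nabla$ component of $[P,T]T^{k-1}u$ is $O(E_{k-1})$. So
$$\|[P,T^k]u\|\le k\|av\|+C\big(E_{k-1}+\sqrt{E_{k-1}W_k}\big).$$
Insert this in (\ref{agmon}), and use the hypothesis, (\ref{negl}), (\ref{W}), and $\|v\|_{-1}\le CE_{k-1}$. For small $\vp$ the result is
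$$\|Pv\|^2\le\tfrac12\|Pv\|^2+C(\|f\|_k+E_{k-1})(\|Pv\|+E_{k-1}).$$
This completes the induction.

Letting $\delta\to0$, we get $\|DN_qf\|_1\le C\|f\|_k$ for $|D|<k$. The remaining normal derivatives are controlled by the equation $\Delta N_qf=-4f$. Interpolation gives the noninteger orders.
\end{proof}

\begin{rem}\label{r1}
The fields used in \cite{SS} are $(1,0)$-fields $X_\vp$ with $X_\vp\rho=e^{h_\vp}$, where $h_\vp$ is uniformly bounded, and $\operatorname{Im}h_\vp$ and $\partial\rho([X_\vp,\partial/\partial\bar z_j])$ tend to zero uniformly on $K$. On a leaf of a Levi flat patch this gives $\db h_\vp\to\alpha^{0,1}$. A weak limit of the $h_\vp$ is then a {\em bounded} primitive of $\alpha$ on the leaf. Proposition~\ref{p1} has no such consequence.
\end{rem}

\sect{3. DOMAINS WITH A LEVI FLAT PATCH}

Assume now that $K$ is the closure of a smoothly bounded open set $\Ko\subset b\Omega$, and that the Levi form vanishes on $K$ (which is automatic for $n=2$). Let $\Gamma$ be the boundary of $K$ in $b\Omega$. A {\em complex tangency} is a point $p\in\Gamma$ with $T_p\Gamma=H_p$, that is, a zero of $\eta|_\Gamma$. It is {\em generic} if this zero is nondegenerate. For $n=2$ the generic tangencies are the elliptic and the hyperbolic points.

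\begin{thm}\label{t1}
Let $\Omega$ be a smooth bounded pseudoconvex domain in $\C^n$, $n\ge2$. Suppose that its set $K$ of infinite type points is a smoothly bounded Levi flat patch, and that all complex tangencies of $\Gamma$ are generic. The following are equivalent:
\begin{itemize}
\item[(i)] every leaf of the Levi foliation of $\Ko$ has trivial infinitesimal holonomy;
\item[(ii)] $N_q$ is exactly regular for $1\le q\le n$;
\item[(iii)] $N_{n-1}$ is exactly regular.
\end{itemize}
\end{thm}

\begin{rem}
The leaves need not be closed, their germinal holonomy may be nontrivial, and they may join the tangencies in any pattern. For $n=2$, (iii) is equivalent to exact regularity of the Bergman projection (\cite{BS90}).
\end{rem}

\begin{rem}
The proof combines ideas from several sources. Lemma~\ref{l2} is a duality in the spirit of Sullivan (\cite{Su}), which also appears in section~4 of \cite{SS}; we derive it as in weak KAM theory (\cite{FS}). Lemma~\ref{l3} is a closing lemma of the kind due to Sacksteder (\cite{Sa}) and Katok (\cite{Ka}). The added difficulty is that the closed orbit must lie inside $K$.
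\end{rem}

Clearly (ii) implies (iii), and (iii) implies (i) by Theorem~\ref{t2} below. We prove that (i) implies (ii) in three stages. First we find weights, large near certain tangencies, that are controlled by $Q$. Next we show that $\alpha$ is either almost exact relative to these weights, or has a nonzero average along a recurrent curve. Finally we close up such a curve.

Let $E$ be the finite set of tangencies, and $d_E$ the distance to $E$ (with $d_E\equiv1$ if $E$ is empty). At $p\in E$ the form $\eta\wedge d\eta$ vanishes to infinite order. By the formal Frobenius theorem and Borel's lemma, there are smooth functions $t$ and $g\ne0$ near $p$ such that $t(p)=0$ and
\begin{equation}\label{flat}
\eta-g\,dt\ \text{ vanishes to infinite order at }p.
\end{equation}
Let $z\in\C^{n-1}$ be the complex linear projection onto $H_p$, centered at $p$. Then $(z,t)$ are coordinates on $b\Omega$. After possibly changing the sign of $t$, we have $K=\{t\le\varphi(z)\}$ near $p$, where $\varphi$ has a nondegenerate critical point at $0$. Call $p$ {\em narrow} if the real Hessian of $\varphi$ has at most one positive eigenvalue, and {\em wide} otherwise. With cutoff functions $\chi_p$ of small support, equal to one near $p$, put
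$$w_\delta=1+\sum_{p\text{ narrow}}\chi_p\,(|z|^2+|t|+\delta^2)^{-1/2},\qquad 0<\delta<1,$$
and extend $w_\delta$ continuously to $\overline\Omega$.

\begin{lem}\label{l1}
We have $\|w_\delta u\|^2\le C_0Q(u)+C_\delta\|u\|_{-1}^2$ for $u\in\mathcal D$, with $C_0$ independent of $\delta$.
\end{lem}

\begin{proof}
It suffices to find smooth functions $\psi_\delta$, bounded on $\overline\Omega$ uniformly in $\delta$, whose complex Hessian on $H$ is at least $c\,w_\delta^2$ at points of $K$. Indeed, we then apply (\ref{twist}) to $\psi_\delta-\sup\psi_\delta$. The errors coming from $u_N$ and from points off $K$ are covered by (\ref{negl}).

At a narrow point, the Hessian of $\varphi$ is negative definite on a real hyperplane. After rotating $z$ and rescaling $t$, we thus have $|z|^2\le C_1(\operatorname{Re}z_1)^2+|t|$ on $K$ near $p$. Consider the cone
$$\mathcal C=\{(z,\sigma)\ne0:\ \sigma\ge0,\ |z|^2\le C_1(\operatorname{Re}z_1)^2+\sigma/2\}.$$
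On $\mathcal C$, the function $G=z_1^2+\sigma$ omits $(-\infty,0]$. So
$$\Psi(z,\sigma)=\frac{|z|^2}{|G|}+(\arg G)^2$$
is smooth near $\mathcal C$, and invariant under $(z,\sigma)\mapsto(az,a^2\sigma)$ for $a>0$. Its complex Hessian in $z$ is $|d(z/\sqrt G)|^2+\frac12|dG/G|^2$, which is positive definite. Put $R^2=|z|^2+\sigma$. By homogeneity, on $\mathcal C$ this Hessian is at least $cR^{-2}$, and $|\partial_z^i\partial_\sigma^j\Psi|\le CR^{-i-2j}$.

Now substitute $\sigma=2(t^2+|z|^6+\delta^4)^{1/2}$. On $K$ near $p$ we have $(z,\sigma)\in\mathcal C$, $\sigma\ge c\,d_E^3$, and $R^2\asymp|z|^2+|t|+\delta^2$; in particular $d_E\le CR$. The $z_j$ are holomorphic coordinates on each leaf. By (\ref{flat}), the first and second derivatives of $\sigma$ along the leaves are $O(d_E^2)$ and $O(d_E)$ respectively, uniformly in $\delta$. Hence the leafwise complex Hessian of $\Psi(z,\sigma)$ is at least $(c-Cd_E)R^{-2}$. By continuity this holds on $K$ near $p$.

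Let $\psi_\delta$ be $\sum\chi_p\Psi$ plus a large fixed multiple of the squared norm on $\C^n$, extended from a neighborhood of $K$ with a uniform bound. The Hessian on $H$ at points of $K$ does not depend on the extension, since the Levi form vanishes there.
\end{proof}

\begin{lem}\label{l2}
Let $\vp>0$. Either there are $\delta>0$ and a real $h\in C^\infty(b\Omega)$ with $\big|(\alpha-dh)|_H\big|\le2\vp w_\delta$ on $K$, or there are $\kappa>0$ and a horizontal Lipschitz curve $\gamma:[0,\infty)\to K$ such that
\begin{itemize}
\item[(a)] $\int_0^s\alpha(\dot\gamma)=-\kappa s+o(s)$;
\item[(b)] $\gamma(s_j)\to\gamma(0)\notin E$ for some sequence $s_j\to\infty$;
\item[(c)] $\dist(\gamma(s),p)\ge c\,e^{-\kappa s/4}$ for all $s$ and all narrow $p$.
\end{itemize}
\end{lem}

\begin{proof}
For $j\ge2$ and $v\in T_xb\Omega$, set
$$F_j(x,v)=\alpha(v)+\vp w_{1/j}(x)|v|+j\big(|\eta(v)|+\dist(x,K)|v|\big).$$
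Suppose that for some $j$, $\int F_j\ge0$ over every closed curve in $b\Omega$. Let $h_0(x)$ be the infimum of $\int F_j$ over curves from a base point to $x$. Then $h_0$ is finite and Lipschitz, and $dh_0\le F_j$ almost everywhere. Mollifying gives a smooth $h$ with $dh(v)\le F_j(x,v)+\vp|v|$. Taking $x\in K$ and $\pm v\in H$ gives the first alternative.

Otherwise there are closed unit speed curves $\gamma_j$ with $\int_{\gamma_j}F_j<0$. Let $\mathcal X$ be the compact space of $1$-Lipschitz curves $\R\to b\Omega$, with the flow given by time translation. Each $\gamma_j$ defines an invariant probability measure on $\mathcal X$. Let $\mu$ be a weak limit point of these measures.

On $\mathcal X$, the function $I(\gamma)=\int_0^1\alpha(\dot\gamma)$ is continuous, and $\int_0^1|\eta(\dot\gamma)|$ is lower semicontinuous. So $\mu$ is carried by horizontal curves in $K$. With $w=\sup_\delta w_\delta\ge1$, monotone convergence gives
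$$\int I\,d\mu+\vp\int w(\gamma(0))\,d\mu\le0 .$$
By the theorems of Birkhoff and Poincar\'e, there is a recurrent $\gamma\in\mathcal X$, horizontal and in $K$, that satisfies (a) and for which $s^{-1}\int_0^sw(\gamma)$ has a finite limit. It is not constant, so a time translation gives (b).

Near a narrow point $p$, let $R=(|z|^2+|t|)^{1/2}$. By (\ref{flat}), $R$ has bounded derivative along $\gamma$. Therefore
$$\int_s^{s+1}w(\gamma)\ge c\log\frac1{R(\gamma(s))}-C .$$
The left side is locally bounded and is $o(s)$. Since $\dist(\cdot,p)\ge cR^2$, (c) follows.
\end{proof}

\begin{lem}\label{l3}
If a curve as in Lemma~\ref{l2} exists, then some leaf has nontrivial infinitesimal holonomy.
\end{lem}

\begin{proof}
We first push $\gamma$ away from $\Gamma$. Write $K=\{r\ge0\}$, with $dr\ne0$ on $\Gamma$. Let $V$ be the projection of $\nabla r$ onto $H$, and $\Phi_\tau$ its flow. Since $Vr=|V|^2$, $\Phi_\tau$ maps $K$ into $K$ for $\tau\ge0$, and it fixes $E$ pointwise. On $K$ we have $\mathcal L_V\eta=\alpha(V)\eta$ and $d\alpha|_H=0$. So $\Phi_1$ preserves horizontal curves in $K$, and changes $\int\alpha$ along them by a bounded amount. By genericity, $r+|V|^2\ge c\,d_E^2$ on $K$. Hence
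$$r(\Phi_1x)=r(x)+\int_0^1|V(\Phi_\tau x)|^2d\tau\ge c\,d_E(\Phi_1x)^2 .$$
Replacing $\gamma$ by $\Phi_1\circ\gamma$, we keep (a)--(c) and gain
\begin{equation}\label{room}
r(\gamma)\ge c\,d_E(\gamma)^2 .
\end{equation}

Next we make detours around the wide points. Let $\beta>0$ be small, and put $\varrho(s)=\beta^{1/3}e^{-\kappa s/4}$. The constants below do not depend on $\beta$. At a wide point, the Morse lemma gives coordinates $(x,x',t)$ with $x\in\R^k$, $k\ge2$, in which $r$ is comparable to $|x|^2-|x'|^2-t$. Along $\gamma$, let $\theta=(\varrho-|x'|-|t|)_+$, and let $O$ be the open set of times at which $|x|<\theta$.

Fix $v\in\R^k$ with $|v|<1/2$. For $s\in O$, replace $x$ by its radial projection from the center $\theta v$ onto the sphere $\{|x|=\theta\}$, leaving $x'$ and $t$ unchanged. For almost every $v$ the centers are never hit. The new curve $\tilde\gamma$ is then continuous, and has speed at most $C|x/\theta-v|^{-1}$ on $O$. Because $k\ge2$, the average of this bound over $v$ is at most $C$ (this is the averaging device of Federer and Fleming). So $v$ can be chosen, at each wide point, such that $\tilde\gamma$ is absolutely continuous and
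\begin{equation}\label{speed}
\int_0^\infty e^{-\kappa s/4}(1+|\dot{\tilde\gamma}|)\,ds\le C .
\end{equation}
We claim that, for small $\beta$,
\begin{equation}\label{detour}
r(\tilde\gamma)\ge c\varrho^2,\qquad|\eta(\dot{\tilde\gamma})|\le C\varrho^6(1+|\dot{\tilde\gamma}|),\qquad a(s):=\int_0^s\alpha(\dot{\tilde\gamma})=\int_0^s\alpha(\dot\gamma)+O(1).
\end{equation}
Off $O$ we have $d_E(\gamma)\ge c\varrho$, by (c) and the definition of $O$, so the first inequality follows from (\ref{room}). On $O$, (\ref{room}) gives
$$r(\tilde\gamma)\ge c\big(|x|^2+|x'|^2+t^2\big)+c\big(\theta^2-|x|^2\big)\ge c'\varrho^2 .$$
The second inequality holds by (\ref{flat}), because on $O$ both curves lie within $C\varrho$ of $p$ and have the same $t$ coordinate. For the third claim, note that $\alpha$ differs from an exact form by $O(d_E)$ near $p$, and use (\ref{speed}). In particular,
$$C^{-1}e^{-5\kappa s/4}\le e^{a(s)}\le Ce^{-3\kappa s/4}.$$

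Now consider the curves $s\mapsto\exp(y(s)T)\tilde\gamma(s)$. Such a curve is horizontal exactly when
$$\dot y=-\big(\exp(yT)^*\eta\big)(\dot{\tilde\gamma})=-\eta(\dot{\tilde\gamma})+\alpha(\dot{\tilde\gamma})\,y+O(y^2|\dot{\tilde\gamma}|).$$
Put $Y=e^{-a}y$. As long as $|Y|\le2\beta$, (\ref{detour}) gives $|\dot Y|\le C\beta^2e^{-\kappa s/4}(1+|\dot{\tilde\gamma}|)$. By (\ref{speed}), every solution with $|y(0)|\le\beta$ therefore satisfies $|Y|\le2\beta$ for all time, if $\beta$ is small. Then $|y|\le C\beta e^{-3\kappa s/4}$, which is much smaller than $\varrho^2$. So these horizontal curves stay in $\Ko$, and each lies in a leaf. The linearized equation gives $\partial y(s)/\partial y(0)=e^{a(s)+O(1)}$, which tends to zero uniformly.

By (b) and (\ref{room}), $\gamma(0)\in\Ko$. For small $\beta$, $\tilde\gamma$ agrees with $\gamma$ at time $0$, and at time $s_j$ for large $j$. Follow the above curves up to time $s_j$, and then return along plaques of a foliation chart at $\gamma(0)$ to the transversal $\{\exp(yT)\gamma(0):|y|\le\beta\}$. For large $j$, this holonomy map sends the transversal into itself and has derivative less than $1/2$. Its fixed point gives a loop in a leaf with $\oint\alpha\ne0$.
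\end{proof}

If (i) holds, Lemma~\ref{l3} excludes the second alternative in Lemma~\ref{l2}, for every $\vp$. By Lemma~\ref{l1}, Proposition~\ref{p1} applies with $m=2\vp w_\delta$, for every $q$. This proves (ii).

\sect{4. COMPLEX HYPERSURFACES IN THE BOUNDARY}

In this section nothing is assumed about $K$. By a complex hypersurface in $b\Omega$ we mean an injectively immersed complex manifold of dimension $n-1$.

\begin{thm}\label{t2}
Let $\Omega$ be a smooth bounded pseudoconvex domain in $\C^n$, $n\ge2$. If $N_{n-1}$ is exactly regular, then $\alpha$ is exact on every complex hypersurface $M\subset b\Omega$.
\end{thm}

\begin{rem}
Suppose that $K$ is contained in a smooth complex hypersurface with boundary $M\subset b\Omega$. Boas and Straube (\cite{BS93}) proved that all $N_q$ are exactly regular if $\alpha$ is exact on $M$. By Theorem~\ref{t2}, their condition is also necessary.
\end{rem}

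\begin{rem}
The reduction to the boundary used below is classical (\cite{GS}), and scaling transversally to $M$ is Barrett's idea (\cite{B92}). On a general domain we cannot identify the scaling limit, since it depends on the boundary away from $M$. We use only that the limit is positive and commutes with dilations.
\end{rem}

Assume that $N=N_{n-1}$ is exactly regular. The proof has four steps. Sobolev norms on $b\Omega$ are written $|\cdot|_s$, and $\Psi$, $F$ denote the harmonic extensions to $\Omega$ of boundary functions $\psi$, $f$.

\medskip\noindent{\em Step 1. A boundary operator with a maximum principle.}
Let $\nu_k=2\partial\rho/\partial\bar z_k$ and $Z=\sum\nu_k\partial/\partial z_k$, so that $\partial_\nu=Z+\bar Z$ is the outer normal derivative. Let $L_a=\sum_ke_a^k\,\partial/\partial z_k$, $a<n$, be a local frame of tangential $(1,0)$-fields, with the $e_a$ orthonormal. Write $\tr$ for the trace of the complex Hessian in this frame. Put
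$$\lambda=\tr\rho\ge0,\qquad\Lambda\psi=\partial_\nu\Psi,\qquad B\psi=\bar Z\Psi|_{b\Omega},\qquad D\psi=\tr\Psi-\lambda\,\partial_\nu\Psi .$$
We have $\tr=\sum L_a\bar L_a-Y$, where $Y$ is a $(0,1)$-field with $Y\rho=-\lambda$. So $Y+2\lambda\bar Z$ is complex tangential. Taking real parts shows that $D\psi$ does not depend on the extension of $\psi$, and that locally
$$D=\tfrac14\sum_{i\ge1}X_i^2+X_0,$$
with all $X_i$ real and horizontal, and $X_1,\dots,X_{2n-2}$ an orthonormal frame of $H$. On $M$ we have $\lambda=0$, and $D$ restricts to $\frac14\Delta_M$, where $\Delta_M$ is the Laplacian of the induced K\"ahler metric.

Let $\omega$ be a constant minus $|z|^2$, with $\omega\ge1$ on $b\Omega$. Then $-D\omega=n-1+\lambda\partial_\nu\omega$. So for a large constant $A$, the operator
$$\mathcal A=-D+\lambda\Lambda+A\lambda$$
satisfies $\mathcal A\omega\ge1\ge c\,\omega$. Commuting with powers of the Laplacian of $b\Omega$ and using the sharp G\aa rding inequality, we get
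$$\operatorname{Re}\langle\mathcal A\psi,\psi\rangle_s\ge c|\nabla_H\psi|_s^2-C_s|\psi|_s^2 .$$
Fix $\mu>0$ large. By elliptic regularization, $\mathcal A+\mu$ has a solution operator $R$ that maps $W^{n+3}(b\Omega)\subset C^3(b\Omega)$ to itself, with
\begin{equation}\label{R}
|Rf|_0+|\nabla_HRf|_0\le C|f|_0 .
\end{equation}
At a negative minimum of $\psi$ we have $D\psi\ge0$ and $\Lambda\psi\le0$. Hence $R$ preserves nonnegativity, and $|f|\le\omega$ implies $|Rf|\le\omega/(\mu+c)$. Therefore
$$G_mf=\sum_{j<m}\mu^jR^{j+1}f$$
converges uniformly to a function $Gf$, with $\sup|Gf-G_mf|\le o(1)\sup|f|$ as $m\to\infty$. The operator $G$ preserves nonnegativity, is bounded in the supremum norm, and satisfies $\mathcal AGf=f$ in the sense of distributions.

\medskip\noindent{\em Step 2. Comparison with $\Box$.}
Identify the $(0,n-1)$-form $\sum(-1)^{k-1}\phi_k\,d\bar z_1\wedge\cdots\widehat{d\bar z_k}\cdots\wedge d\bar z_n$ with $\phi=(\phi_1,\dots,\phi_n)$. Then $\Box=-\frac14\Delta$, and $\db$ becomes $\dv\phi=\sum\partial\phi_k/\partial\bar z_k$. The boundary conditions are
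$$\phi=g\bar\nu\ \text{ for some function }g,\qquad\dv\phi=0\qquad\text{on }b\Omega .$$
Put $J\psi=(\Psi_1,\dots,\Psi_n)$, where $\Psi_k=\partial\Psi/\partial z_k$. We claim that
\begin{equation}\label{inter}
\|(\Box+\mu)^{-1}Jf-JRf\|\le C|f|_0,\qquad f\in W^{n+3}(b\Omega).
\end{equation}

Let $\phi$ be a smooth form in the domain of $\Box$. On $b\Omega$,
$$\dv\phi=\sum\nu_k\bar Z\phi_k+\sum e_a^k\bar L_a(g\bar\nu_k),$$
and the last sum equals $2\lambda g$. So the second boundary condition reads
\begin{equation}\label{bc}
\sum\nu_k\bar Z\phi_k=-2\lambda g .
\end{equation}
Let $\psi=Rf$. Green's formula gives
$$2\langle J\psi,\Box\phi\rangle=\int_{b\Omega}\sum_k\Big((\bar Z\Psi_k)\bar\phi_k-\Psi_k\overline{\bar Z\phi_k}\Big).$$
Since $\Psi$ is harmonic, the first terms sum to $-\bar g\tr\Psi$. In the second, insert $\Psi_k=(Z\Psi)\bar\nu_k+\sum_a(L_a\psi)\bar e_a^k$ and use (\ref{bc}). As $Z\Psi=\Lambda\psi-B\psi$, we obtain
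$$2\langle J\psi,\Box\phi\rangle=\int_{b\Omega}\bar g\,(-D\psi+\lambda\Lambda\psi-2\lambda B\psi)-\int_{b\Omega}\sum_{a,k}L_a\psi\;\overline{e_a^k\bar Z\phi_k}.$$
Also $\langle Jf,\phi\rangle=\frac12\int_{b\Omega}f\bar g-\int_\Omega F\,\overline{\dv\phi}$, and likewise for $\psi$. Because $f=(\mathcal A+\mu)\psi$, it follows that
\begin{multline}\label{green}
\langle Jf,\phi\rangle-\langle J\psi,(\Box+\mu)\phi\rangle=-\int_\Omega(F-\mu\Psi)\overline{\dv\phi}\\
+\int_{b\Omega}\lambda\bar g\big(B\psi+\tfrac A2\psi\big)+\tfrac12\int_{b\Omega}\sum_{a,k}L_a\psi\;\overline{e_a^k\bar Z\phi_k}.
\end{multline}

To estimate the right side, normalize $\|\Box\phi\|=1$. The Morrey--Kohn formula bounds $\|\phi\|$, $\|\dv\phi\|$ and $\int_{b\Omega}\lambda|g|^2$. The form $\phi$ differs from the harmonic extension of $g\bar\nu$ by a solution of the Dirichlet problem that is bounded in $W^2$. Hence $|g|_{-1/2}$ and $|\bar Z\phi_k-B(\bar\nu_kg)|_0$ are bounded. By (\ref{bc}), so is $|Bg|_{-1/2}$.

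The operator $B$ is pseudodifferential, with principal symbol $b=\frac12(|\xi|-\langle\xi,e\rangle)$, where $e$ is a unit vector orthogonal to $H$. Thus $|\partial_\xi b|^2=b/|\xi|$. For any smooth function $\chi$ and large $C$, the operator $C(1+\Lambda)^{-1}B-[B,\chi]^*[B,\chi]$ therefore has order zero and nonnegative principal symbol. The sharp G\aa rding inequality gives
$$|[B,\chi]g|_0^2\le C\big(|Bg|_{-1/2}|g|_{-1/2}+|g|^2_{-1/2}\big)\le C .$$
Using (\ref{bc}) once more, we see that $|Bg|_0$ is bounded, and then so is $|\bar Z\phi|_0$. Since $B^*-B$ has order zero, $|B^*(\lambda g)|_0$ is bounded as well.

By (\ref{R}), the right side of (\ref{green}) is thus at most $C|f|_0\|\Box\phi\|$ in modulus. Smooth forms are a core for $\Box$, because $N$ preserves smoothness. So we may take $\phi=(\Box+\mu)^{-1}\phi'$ with $\phi'\in L^2$ arbitrary, and (\ref{inter}) follows.

The series $\sum\mu^j(\Box+\mu)^{-j-1}$ converges to $N$ in operator norm. Iterating (\ref{inter}) therefore gives
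\begin{equation}\label{comp}
\|JG_mf-NJf\|\le C_m|f|_0+o(1)|f|_{1/2}\qquad(m\to\infty).
\end{equation}
A real $\psi$ can be recovered from $J\psi$, up to a constant. Namely, for $\phi\in L^2$, let $J'\phi$ be the boundary value of the function $U\in W^1(\Omega)$ of mean zero whose differential is closest in $L^2$ to $2\operatorname{Re}\sum\phi_kdz_k$. Then $J'J\psi-\psi$ is constant for real $\psi$. By regularity for the Neumann problem, $J'$ maps $W^s(\Omega)$ continuously to $W^{s+1/2}(b\Omega)$ for $s\ge0$.

\medskip\noindent{\em Step 3. Scaling.}
Suppose that $\alpha$ has a nonzero period on $M$. Shrink $M$ to a connected, relatively compact neighborhood of such a loop. The flow of $T$ gives coordinates $(x,t)\in M\times(-t_0,t_0)$ on an open subset of $b\Omega$. For real $f\in C_c^\infty(M\times\R)$ and small $\vp$, put
$$f_\vp(x,t)=f(x,t/\vp),\qquad v_\vp(x,t)=(Gf_\vp)(x,\vp t).$$
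Then $|f_\vp|_s\le C\vp^{1/2-s}$ for $s\ge0$, and $|v_\vp|\le C\sup|f|$. Let LIM be a Banach limit as $\vp\to0$ that is invariant under $\vp\mapsto a\vp$ for all $a>0$. Define $\mathcal Gf\in L^\infty(M\times\R)$ by
$$\int\mathcal Gf\cdot\chi\,dx\,dt=\operatorname{LIM}\int v_\vp\chi\,dx\,dt,\qquad\chi\in C_c^\infty(M\times\R).$$
The linear operator $\mathcal G$ preserves nonnegativity, is bounded in the supremum norm, and commutes with the dilations $t\mapsto at$, $a>0$. It has two more properties.

First, it solves a leafwise equation. By (\ref{alpha}), a horizontal field $X$ converges under the scaling to $\hat X=X|_M+\alpha(X)\,t\,\partial_t$. So $D$ converges to $\hat D=\frac14\sum\hat X_i^2+\hat X_0$. Test the equation $\mathcal AGf_\vp=f_\vp$ against $\vp^{-1}\chi_\vp$. Since $\lambda\ge0$ vanishes on $M$, we have $\lambda=O(t^2)$. Hence the term $\lambda(\Lambda+A)$ contributes at most $C|\vp^{-1}\lambda\chi_\vp|_1=O(\vp^{1/2})$. Thus
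\begin{equation}\label{model}
-\hat D\,\mathcal Gf=f .
\end{equation}

Second, it is smooth in $t$:
\begin{equation}\label{smooth}
\partial_t^k\mathcal Gf\in L^2(M\times\R),\qquad k\ge1 .
\end{equation}
To see this, let $U_\vp=J'NJf_\vp$. Exact regularity gives $|U_\vp|_k\le C|f_\vp|_k\le C\vp^{1/2-k}$. By (\ref{comp}), $G_mf_\vp$ is the sum of $U_\vp$, a constant, and a remainder $r$ with $|r|_{1/2}\le C_m\vp^{1/2}+o(1)$. Now
$$\int v_\vp\,\partial_t^k\chi=\int Gf_\vp\cdot\vp^{k-1}\partial_t^k(\chi_\vp).$$
For $k\ge1$, the last factor has integral zero and is bounded in $L^1$ and in $W^{-1/2}$. So the constant contributes nothing, while $(G-G_m)f_\vp$ and $r$ contribute $O(C_m\vp^{1/2})+o(1)$. The term $U_\vp$ contributes at most $C\vp^{k-1}|U_\vp|_k|\chi_\vp|_0\le C\|\chi\|_{L^2}$. Letting $\vp\to0$ and then $m\to\infty$ proves (\ref{smooth}).

\medskip\noindent{\em Step 4. Positivity.}
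Fix a nonzero function $\chi\ge0$ in $C_c^\infty(M)$. For $g\in C_c^\infty(\R)$, let
$$Sg(t)=\int_M\mathcal G(\chi\otimes g)(x,t)\,\chi(x)\,dx .$$
By (\ref{smooth}), $Sg\in C^\infty(\R)$. The operator $S$ is positive, is bounded in the supremum norm, and commutes with dilations. So there is a finite positive measure $\sigma$ on $\R$ with
$$Sg(t)=\int g(st)\,d\sigma(s),\qquad t>0 .$$

All moments of $\sigma$ are finite. Indeed, suppose that $\int s^{2m}d\sigma<\infty$. Take $g\ge0$ equal to $t^{2m+2}$ near $0$. Dominated convergence gives $Sg(t)=o(t^{2m})$ as $t\to0^+$. As $Sg$ is smooth and nonnegative on both sides of $0$, it follows that $Sg(t)=O(t^{2m+2})$. Fatou's lemma then gives $\int s^{2m+2}d\sigma<\infty$.

Now fix a nonzero $g\ge0$ supported in $[1,2]$. By what we just showed,
\begin{equation}\label{decay}
Sg(t)=O(t^m)\quad\text{as }t\to0^+,\quad\text{for every }m .
\end{equation}
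On the universal cover $\widetilde M$, write $\alpha=dk$. In the coordinates $x$ and $y=te^{-k(x)}$, the operator $\hat D$ is $\frac14\Delta_M$, acting in $x$ alone. Let $v=\mathcal G(\chi\otimes g)$, lifted to $\widetilde M\times\R$. For $0\le\beta\in C_c^\infty(0,\infty)$, put
$$V(x)=\int v(x,ye^{k(x)})\,\beta(y)\,dy .$$
By (\ref{model}), $V$ is nonnegative and superharmonic on $\widetilde M$. For suitable $\beta$ it is not identically zero.

Choose a deck transformation $\tau$ with $k\circ\tau=k-\ell$, $\ell>0$. Let $B_0\subset\widetilde M$ be a small ball over which $\chi$ has a positive lower bound. The weak Harnack inequality, applied along a chain of balls from $B_0$ to $\tau B_0$ to each of the functions $V\circ\tau^j$, gives
$$\int_{\tau^jB_0}V\ge c^{\,j+1},\qquad j\ge0,$$
for some $c>0$. On the other hand, substituting $t=ye^{k(x)-j\ell}$ and using (\ref{decay}) gives
$$\int_{\tau^jB_0}V\le C\sup_{0<t\le Ce^{-j\ell}}Sg(t)\le C_me^{-jm\ell}$$
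for every $m$. This is a contradiction. Theorem~\ref{t2} is proved, and with it Theorem~\ref{t1}.

\begin{rem}
Both theorems concern exact regularity. We do not prove that $N_{n-1}$ fails to preserve $C^\infty(\overline\Omega)$ when $\alpha$ has a nonzero period, as Christ (\cite{Ch}) did for the worm domains. Nor do we obtain a characterization when $\Gamma$ has degenerate tangencies. Example~\ref{e2} shows that (i) is then not the right condition.
\end{rem}

\sect{5. TWO EXAMPLES}

We use coordinates $(z,w)$ on $\C^*\times\C$, and write $2\log z=x+i\theta$. The domains $W=\{x^2+|w|^2/a^2<b^2\}$ are bounded and strictly pseudoconvex.

\begin{lem}\label{l4}
Let $S=\{\rho_0=0\}$ be a Levi flat hypersurface defined near $\overline W$. Let $u$ be a smooth function such that $K=S\cap\overline W\cap\{u\le0\}$ is connected and contained in $W$. Suppose that on $S\cap\overline W\cap\{u>0\}$ the leafwise gradient and Laplacian satisfy
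$$u\le C|\nabla_{\mathcal F}u|,\qquad\Delta_{\mathcal F}u\ge-C|\nabla_{\mathcal F}u| .$$
Then there is a smooth bounded pseudoconvex domain whose boundary contains $K$ and is strictly pseudoconvex off $K$.
\end{lem}

\begin{proof}
Let $\chi=e^{-A/u}$ for $u>0$ and $\chi=0$ otherwise, with $A$ large, and let $\rho=\rho_0+\chi(u)$. Shrink $W$ slightly. At a point of $\{\rho=0\}\cap\overline W$ with $u>0$, let $L$ be a unit complex tangent vector. The point and the vector are within $C(\chi+\chi'|Lu|)$ of a point of $S$ and a unit complex tangent vector there. Since $\chi=u^2\chi'/A$, and $\chi'$ is uniformly small, the hypotheses give $|Lu|\ge cu$ and
$$\partial\db\rho(L,\bar L)\ge\chi''|Lu|^2-C\chi'|Lu|\ge\chi'|Lu|\big(c(A/u-2)-C\big)>0 .$$
By Sard's theorem we may assume that $bW$ is transverse to $\{\rho=0\}$. Round the corner of $W\cap\{\rho<0\}$ by a regularized maximum of strictly plurisubharmonic defining functions, and take the component adjacent to $K$.
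\end{proof}

\begin{exa}\label{e1}
Let $\rho_0=\operatorname{Im}w+x|w|^2$ and $u=x^2+|w|^2/a^2-1$, with $b=2$ and $a$ small. On $S\setminus\{w=0\}$ we have $1/w=s+ix$, with $s$ real and large in modulus. The leaves there are given by $s+\theta=\text{const}$. Along them $\partial u/\partial\theta\ne0$, while on the leaf $w=0$ we have $\partial u/\partial x\ne0$ where $u\ge0$. So Lemma~\ref{l4} applies, and $\Gamma$ has no complex tangencies.

Off $w=0$, the closed form $ds+d\theta$ defines the foliation. The holonomy of the annulus $w=0$ is generated by $t\mapsto t/(1+4\pi t)$, where $t=1/s$. Thus (i) holds, and all $N_q$ are exactly regular by Theorem~\ref{t1}.

The leaves in $w\ne0$ spiral towards the annulus, so they are not closed. On them $\alpha$ has the unbounded primitive $2\log|w|+O(1)$. By Remark~\ref{r1}, the vector fields of \cite{SS} do not exist on this domain.
\end{exa}

\begin{exa}\label{e2}
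Let $t+i\rho_0=we^{-ix}$ and $u=t^2-t+\beta(x)$, where $\beta\ge0$ is smooth and convex, with zero set $[-1,1]$. Take $a=1$ and $b$ large. The leaves of $S$ are given by $t=ce^{-\theta}$. In the leaf coordinates $(x,\theta)$,
$$\nabla u=(\beta',\,t-2t^2),\qquad\Delta u=\beta''+4t^2-t .$$
We have $(t^2-t)_+\le|t-2t^2|$, $4t^2-t\ge-2|t-2t^2|$, and $\beta\le C|\beta'|$ on $\overline W$. So Lemma~\ref{l4} applies.

The set $K=S\cap\{t(1-t)\ge\beta(x)\}$ is smoothly bounded. Each leaf of $\Ko$ is closed in $\Ko$, and it is simply connected, being a copy of the convex region $\{t(1-t)>\beta(x)\}$ in the $(x,t)$-plane. However, $\Gamma$ contains the annulus $\{w=0,\ |x|<1\}$, on which $\alpha$ has period $\pm4\pi$. By Theorem~\ref{t2}, $N_1$ is not exactly regular. So Theorem~\ref{t1} fails without an assumption on the tangencies, even when all leaves are closed discs.
\end{exa}

\end{document}
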